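\documentclass[a4paper]{article}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}

\newcommand{\T}{\mathbf T}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dd}{\,\mathrm d}

\title{A central limit theorem for area-preserving flows on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a $C^\infty$ flow on the two-torus that preserves the Lebesgue measure and satisfies the central limit theorem. The ergodic integrals of every smooth function of mean zero, divided by a common normalization $a(T)$, converge in law to a Gaussian along all times, and the variance is not identically zero. The invariance principle holds as well. One has $a(T)=o(\sqrt T)$, and $a(T)/\sqrt T$ may tend to zero arbitrarily slowly. This is optimal among torus flows whose vector field has a nonzero derivative at each of its zeros. We deduce that a closed connected surface carries a smooth area-preserving flow satisfying the central limit theorem if and only if it is not the sphere, the projective plane or the Klein bottle.
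\end{abstract}

\section{Introduction}

Gaussian fluctuations are usually taken as a sign of chaos. It is therefore natural to ask how simple a smooth system with such fluctuations can be. Let $(\Phi_t)$ be a smooth flow on a closed manifold $M$, preserving a probability measure $\zeta$ with a smooth positive density; smooth always means $C^\infty$. Following \cite{ddkn,dfk}, we say that the flow \emph{satisfies the central limit theorem} (CLT) with normalization $a(T)>0$ if, for every smooth $A:M\to\R$ of mean zero,
\begin{equation}\label{clt}
\frac1{a(T)}\int_0^TA\circ\Phi_t\dd t
\end{equation}
converges in law on $(M,\zeta)$ to a centered Gaussian as $T\to\infty$, and if the limiting variance is positive for at least one $A$. The CLT is called \emph{classical} when $a(T)=\sqrt T$.

Geodesic flows of hyperbolic surfaces give examples in dimension three \cite{sin}. Thouvenot asked whether the CLT forces positive entropy. Dolgopyat, Dong, Kanigowski and N\'andori \cite{ddkn} found an analytic flow of zero metric entropy with $a(T)=T/\ln^{1/4}T$, and Dolgopyat, Fayad and Kanigowski \cite{dfk} found one with $a(T)=\sqrt T$. Recently Colbrook and Stepaniants \cite{cs} obtained the classical CLT for an analytic flow of zero topological entropy in dimension five. These examples are all built from skew products, and the Gaussian law comes from a rapidly mixing action in the fibre.

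It is also asked in \cite[Problem 5.8]{ddkn} whether a given compact manifold carries a smooth conservative system satisfying the CLT. The problem is stated there for diffeomorphisms. We solve its continuous-time version in dimension two. In this dimension every flow has zero topological entropy \cite{you}, and there is no room for a mixing fibre.

We know of no earlier smooth surface flow for which (\ref{clt}) has a nondegenerate limit law along all times. The limit laws of translation flows found by Bufetov \cite{buf} have compact support and depend on the sequence of times. The limit theorem of Lorenzo-Laguno \cite{lor} for Arnol'd flows is of Cauchy type, and the flow itself is chosen at random. For irrational rotations, Gaussian limits are known for specially constructed irregular functions \cite{bur}, and for a step function along subsequences \cite{huv}.

We now state the results. Let $\T=\R/\Z$, and let $|u|_\T$ be the distance from $u$ to the integers. The first statement limits what can be expected on the torus.

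\begin{Proposition}\label{obstruction}
Consider a smooth area-preserving flow on $\T^2$ whose vector field has a nonzero derivative at each of its zeros. If it satisfies the CLT with normalization $a(T)$, then $\liminf_{T\to\infty}a(T)/\sqrt T=0$.
\end{Proposition}

Our main result is that the CLT can nevertheless hold, with a normalization as close to $\sqrt T$ as one wishes. An irrational number $\alpha$ is of \emph{constant type} if, for some $c>0$,
\begin{equation}\label{type}
|k\alpha|_\T\ge c/|k|\qquad(k\in\Z,\ k\ne0).
\end{equation}
We write $W$ for standard Brownian motion.

\begin{Proposition}\label{main}
Let $\alpha\in(0,1)$ be of constant type, and let $b(T)=o(\sqrt T)$ be a positive function. There exist $\beta>\alpha$, a smooth function $f\ge0$ on $\T$ whose zero set is a Cantor set $Q$ of measure $1/2$, and a function $a$ with
\[
b(T)=o(a(T)),\qquad a(T)=o(\sqrt T),
\]
such that the Lebesgue measure preserving flow on $\T^2$ given by
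\begin{equation}\label{flow}
\dot x=\alpha+\beta\cos2\pi y,\qquad \dot y=f(x)
\end{equation}
has the following property. For every smooth $A$ of mean zero, the path
\[
t\mapsto\frac1{a(T)}\int_0^{tT}A\circ\Phi_s\dd s
\]
converges in law in $C[0,1]$ to $\sigma(A)W$ as $T\to\infty$. Here
\begin{equation}\label{sigma}
\sigma^2(A)=\frac{\ln2}{\gamma}\int_Q\big(A(x,y_+)^2+A(x,y_-)^2\big)\dd x,
\end{equation}
where $y_\pm$ are the two zeros of $\alpha+\beta\cos2\pi y$ and $\gamma=2\pi\sqrt{\beta^2-\alpha^2}$.
\end{Proposition}
\emph{Remark.} The fixed points of (\ref{flow}) form the set $Q\times\{y_+,y_-\}$, and $\partial\dot x/\partial y\neq0$ there. So Proposition \ref{obstruction} applies to these flows, and the condition $b(T)=o(\sqrt T)$ cannot be relaxed to $b(T)=O(\sqrt T)$. The normalization is explicit, see (\ref{norm}). With the choice $n_l=4^l$ in Section \ref{secmain}, $a(T)^2$ is of order $T\ln\ln T/\sqrt{\ln T}$.

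\begin{Corollary}\label{surfaces}
A closed connected surface, orientable or not, carries a smooth flow that preserves a smooth positive density and satisfies the CLT if and only if it is not the sphere, the projective plane or the Klein bottle.
\end{Corollary}

A conservative flow on the circle is periodic or trivial. Hence two is the smallest dimension in which a conservative flow can satisfy the CLT.

\medskip
\noindent\emph{Question.} Can a surface flow satisfy the classical CLT, if the genus is higher or the fixed points are more degenerate than in Proposition \ref{obstruction}? Can an analytic surface flow satisfy the CLT? Our results do not answer these questions.
\medskip

Section \ref{secobs} contains the proof of Proposition \ref{obstruction} and explains the idea of the construction. Section \ref{secsel} is purely probabilistic and can be read on its own. Proposition \ref{main} and Corollary \ref{surfaces} are proved in Section \ref{secmain}.

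The letters $c$ and $C$ stand for positive constants whose values may change. We write $e(u)=e^{2\pi iu}$, and $\Var$ denotes the total variation of a function on $\T$.

\section{Proof of Proposition \ref{obstruction}}\label{secobs}

Let $\alpha$ be irrational. For $\psi\in L^1(\T)$ we use the \emph{centered} sums
\[
S_j\psi(u)=\sum_{i=0}^{j-1}\psi(u+i\alpha)-j\int_\T\psi .
\]
By a denominator we mean the denominator of a convergent of $\alpha$. The Denjoy--Koksma inequality \cite{her} states that, for every denominator $q$,
\begin{equation}\label{dk}
\|S_q\psi\|_\infty\le\Var(\psi).
\end{equation}

Given $K:\T\to\R$ and $u_0\in\T$, write $K=K^{\le r}+K^{>r}$, where $K^{\le r}$ equals $K$ on $\{|u-u_0|_\T\le r\}$ and vanishes elsewhere. We call $K$ a \emph{square root kernel} of size $\kappa$, centered at $u_0$, if
\begin{equation}\label{kernel}
|K(u)|\le\kappa\,|u-u_0|_\T^{-1/2},\qquad \Var(K^{>r})\le\kappa\, r^{-1/2}\quad(r>0).
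\end{equation}
Such kernels appear as densities of images of smooth measures under a map with a nondegenerate critical point. Indeed, at distance $r$ from the critical value the density is $O(r^{-1/2})$ and its derivative is $O(r^{-3/2})$.

\begin{Lemma}\label{cut}
Let $K$ be a square root kernel of size $\kappa$, and let $q$ be a denominator. Then
\[
\|K(\cdot+s)-K\|_1\le C\kappa\sqrt{|s|},\qquad \|S_qK\|_1\le C\kappa\sqrt q .
\]
If $K\ge0$, then also $S_qK\ge-C\kappa\sqrt q$.
\end{Lemma}
\emph{Proof.} We have $\|K^{\le r}\|_1\le4\kappa\sqrt r$. For the first bound take $r=|s|$ and use $\|\psi(\cdot+s)-\psi\|_1\le|s|\Var(\psi)$ for $\psi=K^{>r}$. For the others take $r=1/q$ and apply (\ref{dk}) to $K^{>r}$. If $K\ge0$, then $S_qK^{\le r}\ge-q\|K^{\le r}\|_1$. $\square$

\begin{Lemma}\label{ergodic}
A flow that satisfies the CLT is ergodic.
\end{Lemma}
\emph{Proof.} Otherwise the time averages of some smooth $A$ of mean zero converge to a bounded nonconstant function $A^*$. Suppose $T/a(T)\to c\in(0,\infty]$ along a subsequence. Then (\ref{clt}) either is not tight or converges to $cA^*$, which is not Gaussian. So $T/a(T)\to0$. But then all limiting variances vanish. $\square$

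\medskip
\noindent\emph{Proof of Proposition \ref{obstruction}.} By Lemma \ref{ergodic}, the flow has a nonperiodic recurrent orbit. It therefore has a simple closed transversal $\Gamma$ (see \cite{nz}). The contraction of the area form with the vector field is a closed $1$-form. Scale the area form so that the integral of this $1$-form over $\Gamma$ is $1$. In particular $\Gamma$ is not null-homologous, and cutting along it gives an annulus. On the annulus the $1$-form is $\mathrm dH$, where $H$ takes values in $\T$.

In the coordinate $u=H$, the return map to $\Gamma$ is almost everywhere a rotation. Its angle $\alpha$ is irrational, by ergodicity. For smooth $A$, let $\varphi_A(u)$ be the integral of $A$ along the orbit from $u$ to its first return. Since the area element is $\mathrm du\dd t$, the function $\varphi_A$ is the density of the image under $H$ of $A$ times the area. The flow is the special flow over the rotation with roof $\varphi=\varphi_1$. Let $\bar\varphi=\int_\T\varphi$.

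Let $A$ be nonnegative near the set of fixed points. Near a fixed point the Hessian of $H$ is nonzero, so the Morse lemma with a parameter gives coordinates in which $H=\pm y^2+H_0(x)$. Split $A$ by a partition of unity into finitely many nonnegative terms supported in such charts, and one term supported away from the fixed points. The last term contributes a function of bounded variation to $\varphi_A$. Each of the others contributes an integral over $x$ of nonnegative square root kernels of bounded size, centered at $H_0(x)$. By Lemma \ref{cut} and (\ref{dk}), for every denominator $q$,
\begin{equation}\label{onesided}
\|S_q\varphi_A\|_1\le C\sqrt q,\qquad S_q\varphi_A\ge-C\sqrt q .
\end{equation}

Suppose also that $A$ has mean zero. Take $T=\bar\varphi q$, and let $r$ be the number of returns up to time $T$ of a point lying over $u$. The following estimates hold in probability as $q\to\infty$. Since the law of $u$ is absolutely continuous, estimates for uniformly distributed $u$ may be used, and then $u+q\alpha$ is uniformly distributed too.

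By (\ref{onesided}) for the function $1$, we have $S_q\varphi(u)=O(\sqrt q)$. Apply the ergodic theorem, forward and backward, at the point $u+q\alpha$. For $\varphi$ it gives $r-q=O(\sqrt q)$. For $\varphi_A$ it then gives $S_r\varphi_A(u)-S_q\varphi_A(u)=o(\sqrt q)$. The two incomplete passages contribute $O(1)$, because the area is invariant. Thus
\[
\int_0^TA\circ\Phi_t\dd t=S_q\varphi_A(u)+o(\sqrt q).
\]
If $\liminf a(T)/\sqrt T>0$, then (\ref{onesided}) shows that the limit law of (\ref{clt}) is supported on a half-line. Being Gaussian, it has variance zero.

Finally, choose a smooth $A_0$ of mean zero that equals $1$ near the fixed points. Any smooth $A$ of mean zero is the difference of $A+\|A\|_\infty A_0$ and $\|A\|_\infty A_0$, and the argument applies to both. So all limiting variances vanish, which is a contradiction. $\square$

\medskip
This proof indicates how to look for an example; the present paragraph is only heuristic. For a square root kernel, $S_NK/\sqrt N$ exceeds a large number $x$ with probability of order $x^{-2}$. This tail is just inside the domain of attraction of the Gaussian law. An average of $J$ independent copies of $S_NK$ is therefore nearly Gaussian, on the scale $\sqrt{N\ln J/J}$. We arrange that the critical values of $H$ form a Cantor set which, at resolution $1/N$, looks like $J$ randomly placed points, with $J\to\infty$ slowly. Power singularities of roof functions go back to Kochergin \cite{koc}, and finitely many randomly placed ones are used in \cite{dfk} to obtain lower bounds on ergodic integrals. Here one choice of the positions has to imitate independence at every scale. The next section provides such a choice.

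\section{A selection principle}\label{secsel}

Let $\Omega$ be a countable product of copies of $\{0,1\}$, with the uniform product measure $\PP$. Let $(\mathcal F_m)$ be an increasing sequence of $\sigma$-algebras, each generated by finitely many coordinates. The proof below is the one-sided form of the Lov\'asz local lemma used by Peres and Schlag \cite{ps}.

\begin{Proposition}\label{select}
Let $(d_n)$ be a nondecreasing sequence of integers tending to infinity, with $d_n\le n/4$ and $d_{n-2d_n}\ge d_n/2$ for large $n$. Let $\Delta_n\ge0$ be measurable functions on $\Omega$. Suppose that

$1)$ the largest oscillation of $\Delta_n$ on an atom of $\mathcal F_{n+d_n}$ tends to $0$;

$2)$ for every $\eta>0$, one has $\PP(\Delta_n>\eta\mid\mathcal F_{n-d_n})\le d_n^{-2}$ for all large $n$.

\noindent Then there exists $\xi\in\Omega$ such that $\Delta_n(\xi)\to0$.
\end{Proposition}
\emph{Proof.} Choose $\eta_n\to0$ and $n_*$ such that, for $n>n_*$, the bound in 2) holds with $\eta=\eta_n$, the conditions on $d_n$ hold, and $d_n\ge32$. For $n>n_*$, let $p_n=d_n^{-2}$, and let $B_n$ be the union of the atoms of $\mathcal F_{n+d_n}$ on which $\Delta_n>\eta_n$ everywhere. For $n\le n_*$, let $p_n=0$ and $B_n=\emptyset$. Let $\Omega_n$ be the complement of $\bigcup_{i\le n}B_i$. We show by induction that
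\begin{equation}\label{lll}
\PP(\Omega_n)\ge(1-2p_n)\PP(\Omega_{n-1}).
\end{equation}
This is clear for $n\le n_*$. For $n>n_*$ we have $\Omega_{n-2d_n}\in\mathcal F_{n-d_n}$, so
\[
\PP(B_n\cap\Omega_{n-1})\le\PP(B_n\cap\Omega_{n-2d_n})\le p_n\PP(\Omega_{n-2d_n}).
\]
Also $\sum_{n-2d_n<i<n}p_i\le8/d_n\le1/4$. The induction hypothesis thus gives $\PP(\Omega_{n-2d_n})\le2\PP(\Omega_{n-1})$, and (\ref{lll}) follows.

The sets $\Omega_n$ are therefore nonempty, compact and decreasing. If $\xi$ lies in all of them, then for $n>n_*$ its atom in $\mathcal F_{n+d_n}$ contains a point where $\Delta_n\le\eta_n$. We conclude by 1). $\square$

\medskip
To check 2) we will use McDiarmid's inequality \cite{mcd}. Let $X$ be a function of $J$ independent variables, and suppose that changing any one of them changes $X$ by at most $\epsilon$. Then
\begin{equation}\label{mcd}
\PP(|X-\E X|>\eta)\le2\exp\big(-2\eta^2/(J\epsilon^2)\big).
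\end{equation}

\section{Proof of Proposition \ref{main} and Corollary \ref{surfaces}}\label{secmain}

\emph{Proof of Proposition \ref{main}.} We first define a family of flows indexed by a sequence of binary digits $\xi$. All constants below are independent of $\xi$.

Let $g(y)=\alpha+\beta\cos2\pi y$ and $G(y)=\int_0^yg$. For $\beta>\alpha$, the function $g$ has two zeros $0<y_-<y_+<1$, and $g'(y_\pm)=\pm\gamma$. The number $G(y_-)-G(y_+)$ depends continuously on $\beta$. It tends to $0$ as $\beta\to\alpha$ and to infinity as $\beta\to\infty$. Fix $\beta$ so that
\begin{equation}\label{beta}
G(y_-)-G(y_+)=1,
\end{equation}
and let $u_0=-G(y_\pm)\in\T$.

Fix integers $n_0=0$, $n_1\ge4$ and $n_{l+1}\ge4n_l$, such that for $l\ge1$
\begin{equation}\label{slow}
b(T)^2\le4^{-l}T\qquad(T\ge2^{n_l}).
\end{equation}
Let $\delta_l=2^{-n_l}$. Note that $n_l\ge4^l$ for $l\ge1$.

Start from $I_\emptyset=[0,3/4]$, and call $(3/4,1)$ the gap of level $0$. For each binary word $w$ of length $|w|=l-1$, remove from the middle of $I_w$ an open interval of length $4^{-l}/2$, called a gap of level $l$. Let $I_{w0}$ and $I_{w1}$ be the remaining left and right intervals. The resulting Cantor set $Q$ has measure $1/2$, and $Q\cap I_w$ has measure $2^{-|w|-1}$.

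Let $\Omega$ be the set of families $\xi=(\xi_{w,m})$ of binary digits, indexed by nonempty words $w$ and integers $m>n_{|w|}$. Let $\mathcal F_m$ be generated by the digits $\xi_{w,m'}$ with $m'\le m$; there are finitely many of them. If $w$ has length $l$ and last letter $i$, set
\[
t_w=2i\delta_l+\sum_{m>n_l}\xi_{w,m}2^{-m}.
\]
Under $\PP$, the $t_w$ are independent and uniform on $[0,\delta_l]$ or on $[2\delta_l,3\delta_l]$. For $x\in Q$, define
\[
F(x)=\sum_{w\ne\emptyset\,:\,x\in I_w}t_w,
\]
and put $F(x+1)=F(x)+1$. The increment of $F$ across a gap of level $l$ lies in $[\delta_l/2,4\delta_l]$. Let $\chi$ be the function on $[0,1]$ with $\chi(0)=0$, $\chi(1)=1$ and $\chi'(s)$ proportional to $\exp(-1/(s(1-s)))$. On a gap $(p,p')$, set
\[
F(x)=F(p)+\big(F(p')-F(p)\big)\,\chi\Big(\frac{x-p}{p'-p}\Big).
\]
Let $f=F'$ on the gaps and $f=0$ on $Q$.

For a smooth function $h$ on $\T$, let $K_h$ be the density of the image of the measure $h(y)\dd y$ on $[0,1]$ under $y\mapsto-G(y)\bmod1$. The two critical points of $G$ are nondegenerate, and the endpoints only produce two jumps. So $K_h$ is a square root kernel of size $C\|h\|_{C^1}$, centered at $u_0$.

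\begin{Lemma}\label{special}
For every $\xi$, the function $F$ is smooth and $F'=f$. The flow $(\ref{flow})$ is isomorphic to a special flow over the rotation by $\alpha$. The integral of a smooth function $A$ over the passage that starts at $u$ is
\begin{equation}\label{phiA}
\varphi_A(u)=\int_0^1K_{A(x,\cdot)}\big(u-F(x)\big)\dd x .
\end{equation}
In particular the roof $\varphi=\varphi_1$ has integral $1$.
\end{Lemma}
\emph{Proof.} The restriction of $f$ to the gaps of level $l$, extended by zero, is smooth, with $C^r$ norm at most $C_r\delta_l4^{l(r+1)}$. These norms are summable in $l$, so $f$ is smooth. The function $F$ is continuous and strictly increasing. The set $F(Q)$ is covered by $2^l$ intervals of length $4\delta_{l+1}$, so it has measure zero. Hence $F(x)-F(0)=\int_0^xf$.

Lift the flow to the cylinder $\T\times\R$. There $H=F(x)-G(y)\bmod1$ is a Hamiltonian for it. For $u$ outside the null set $F(Q)+u_0+\alpha\Z$, the level $\{H=u\}$ contains no fixed point. It is the graph $x=F^{-1}(u+G(y))$, $y\in\R$, so it is a single orbit, along which $y$ increases from $-\infty$ to $\infty$. A passage is the part of this orbit in the strip $0\le y<1$. Since $H(x,0)=H(x,1)+\alpha$, the next passage on the torus has parameter $u+\alpha$. By the coarea formula the area element is $\mathrm du\dd t$. So $\varphi_A$ is the density of the image under $H$ of the measure $A\dd x\dd y$ on the strip, which is (\ref{phiA}). $\square$

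\medskip
We next fix the scales. For $n\ge n_1+6$, define $l=l(n)$, $N$, $J$ and $m_n$ by
\[
n_l+6l\le n<n_{l+1}+6(l+1),\qquad N=2^n,\qquad J=2^l,\qquad m_n=\min(n-6l,n_{l+1}).
\]
Then
\begin{equation}\label{scales}
n_l\le m_n\le n_{l+1},\quad n-6l-6\le m_n\le n-6l,\quad n+2l<n_{l+2},\quad J\le\sqrt n .
\end{equation}
Let $\lambda(m)$ be the largest $j$ with $n_j\le m$. The normalization is given by
\begin{equation}\label{norm}
a(T)^2=T\Lambda_n\quad(2^n\le T<2^{n+1}),\qquad\Lambda_n=\sum_{m=n}^{n+l-1}2^{-\lambda(m)} .
\end{equation}
In this sum $\lambda(m)$ is $l$ or $l+1$. Hence
\begin{equation}\label{Lambda}
l/(2J)\le\Lambda_n\le l/J,\qquad\Lambda_{n+1}/\Lambda_n\to1 .
\end{equation}
With (\ref{slow}), this gives $b(T)=o(a(T))$ and $a(T)=o(\sqrt T)$. Note also that $\sqrt{N/J}=o(a(N))$. All errors of size $\sqrt{N/J}$ will thus be negligible.

For $L\ge1$, consider the translation invariant seminorm
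\[
[\psi]_L=\int_\T\max_{j\le L}|S_j\psi(u)|\dd u .
\]
To estimate it we split a sum into blocks by Ostrowski's numeration and apply (\ref{dk}) to each block, as in \cite{huv}. Since $\alpha$ is of constant type, consecutive denominators have bounded ratios. The greedy algorithm thus writes any $j$ as a sum of denominators, each used a bounded number of times. This gives the second of the bounds
\begin{equation}\label{easy}
[\psi]_L\le2L\|\psi\|_1,\qquad[\psi]_L\le C\ln(2L)\Var(\psi);
\end{equation}
the first is trivial. We will also use that, by (\ref{type}), any $L$ consecutive points of an orbit are $c/L$-separated.

\begin{Lemma}\label{maximal}
Let $K$ be a square root kernel of size $\kappa$. For every interval $I\subset\T$ and every $L\ge1$,
\[
\int_I\max_{j\le L}|S_jK|\dd u\le C\kappa\big(\sqrt{|I|}+|I|\sqrt L\big).
\]
In particular $[K]_L\le C\kappa\sqrt L$. If $K\ge0$, then $S_jK\ge-C\kappa\sqrt j$ for all $j$.
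\end{Lemma}
\emph{Proof.} Assume $\kappa=1$, and let $2^p\le j<2^{p+1}$. Write $K=K^{\le r}+\sum_{i=1}^pK_i$, where $r=2^{-p-1}$ and $K_i$ is the part of $K$ on $\{2^{-i-1}<|u-u_0|_\T\le2^{-i}\}$. Both $\|K_i\|_\infty$ and $\Var(K_i)$ are at most $C2^{i/2}$.

The decomposition of $j$ has at most $C(1+p-i)$ blocks of length at least $2^i$. By (\ref{dk}), each of them contributes at most $C2^{i/2}$ to $S_jK_i$. The other blocks form an orbit segment of length at most $C2^i$, which meets the support of $K_i$ a bounded number of times. Since $\|K_i\|_1\le C2^{-i/2}$, this segment also contributes at most $C2^{i/2}$. Summing over $i$, and using $j\|K^{\le r}\|_1\le C\sqrt j$, we get
\[
S_jK(u)=\sum_{s<j}K^{\le r}(u+s\alpha)+O(\sqrt j).
\]
This proves the last assertion. The sum on the right has a bounded number of nonzero terms. Therefore
\[
\max_{j\le L}|S_jK(u)|\le C\sqrt L+C\max_{s<L}|u+s\alpha-u_0|_\T^{-1/2}.
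\]
The last maximum exceeds $\sqrt L$ only within distance $1/L$ of one of the points $u_0-s\alpha$. At most $C(1+L|I|)$ of these neighbourhoods meet $I$, and each contributes at most $C\min(\sqrt{|I|},L^{-1/2})$ to the integral. $\square$

\medskip
We now replace $\varphi_A$ by a sum of $J$ bounded terms. For $|w|=l$, let $x_w$ be the left endpoint of $I_w$. Let $\mu_w$ be the image under $F$ of the normalized Lebesgue measure on $Q\cap I_w$. Let $\rho$ be the uniform probability measure on $[0,1/(NJ)]$, and set
\[
\psi_{A,n}=\frac1{2J}\sum_{|w|=l}K_{A(x_w,\cdot)}*\rho*\mu_w .
\]

\begin{Lemma}\label{approx}
For every $\xi$, one has $[\varphi_A-\psi_{A,n}]_N\le C\|A\|_{C^2}\sqrt{N/J}$.
\end{Lemma}
\emph{Proof.} Assume $\|A\|_{C^2}\le1$, and split the integral (\ref{phiA}) in three parts.

First take the gaps of level at least $l$, together with the two end pieces of relative length $1/J$ of each other gap. This set has measure $O(1/J)$. By Lemma \ref{maximal}, its contribution has seminorm $O(\sqrt N/J)$.

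Next take the remaining middle parts of the gaps of level less than $l$. There are at most $J$ of them. On each, $f\ge c\,\delta_{l-1}e^{-2J}$, and $f$ is monotone on both halves. For fixed $y$, the image under $F$ of $A(x,y)\dd x$ on such a part therefore has a density of variation at most $Ce^{2J}/\delta_{l-1}$. Translate it by $-G(y)$ and integrate over $y$. Since $J\le\sqrt n$ and $n_{l-1}\le n/4$, the total contribution of the middle parts has variation at most
\[
C\sqrt n\,e^{2\sqrt n}N^{1/4}\le CN^{1/3}.
\]
By (\ref{easy}), its seminorm is $O(\sqrt{N/J})$.

Finally, on $Q\cap I_w$ replace $A(x,\cdot)$ by $A(x_w,\cdot)$. As $|I_w|\le1/J$, the total cost is $O(\sqrt N/J)$ by Lemma \ref{maximal}. By Lemma \ref{cut} and (\ref{easy}), convolving with $\rho$ costs at most $CN/\sqrt{NJ}=C\sqrt{N/J}$. $\square$

\medskip
We now let $\xi$ be random. Freeze the digits that generate $\mathcal F_{m_n}$, and all the digits of the words shorter than $l$. Let $\PP_n$ and $\E_n$ denote probability and expectation over the other digits. The estimates below are uniform in the frozen values.

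The free digits fall into $J$ independent groups, one for each word $w$ of length $l$ together with its extensions. The measure $\mu_w$ depends only on the group of $w$. More precisely, $\mu_w$ is the translate, by $t_w$ plus a frozen constant, of a measure $\nu_w$ that depends only on the proper extensions of $w$. By (\ref{scales}), no digit of these extensions is frozen. Moreover $t_w$ is independent of $\nu_w$, and uniform on an interval of length $2^{-m_n}\ge J^6/N$.

\begin{Lemma}\label{moments}
Let $h$ be real with $\|h\|_{C^2}\le1$. Let $|w|=l$, $u\in\T$, $N/J\le L\le N$, and $Z=S_L(K_h*\rho*\mu_w)(u)$. Then
\[
|Z|\le C\sqrt{NJ},\qquad|\E_nZ|\le C\sqrt N\,J^{-3/2},\qquad\E_nZ^2\le CLl .
\]
If moreover $L\ge\tau N$ for a fixed $\tau>0$, then
\begin{equation}\label{second}
\E_nZ^2=\frac{2\ln2}\gamma\big(h(y_+)^2+h(y_-)^2\big)\,LJ\Lambda_n+O_\tau(N).
\end{equation}
\end{Lemma}
\emph{Proof.} Fix $\nu_w$, and let $\psi=K_h*\rho*\nu_w$ and $P=S_L\psi$. Lemma \ref{maximal}, for intervals of length $1/(NJ)$, gives $\|P\|_\infty\le C\sqrt{NJ}$. The variable $Z$ is the value of $P$ at a uniform point of an interval $I$ with $|I|\ge J^6/N$.

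We first compare averages over $I$ with integrals over $\T$. Let $q$ be the largest denominator not exceeding $N/J^3$, so that $q|I|\ge cJ^3$. For $0\le j<q$,
\[
P(v+j\alpha)-P(v)=S_j\psi(v+L\alpha)-S_j\psi(v).
\]
By Lemma \ref{maximal}, the average over $v\in I$ of the absolute value of this difference is at most $C\sqrt q$. So replacing $I$ by $I+j\alpha$ changes the average of $P$ by $O(\sqrt q)$, and that of $P^2$ by $O(\sqrt q\,\|P\|_\infty)$. On the other hand, (\ref{dk}) gives
\[
\frac1{q|I|}\sum_{j<q}\mathbf 1_{I+j\alpha}=1+O(J^{-3}).
\]
Average over $j$, and recall that $\int_\T P=0$. We obtain
\begin{equation}\label{local}
\frac1{|I|}\int_IP=O(\sqrt N\,J^{-3/2}),\qquad\frac1{|I|}\int_IP^2=\int_\T P^2+O(N/J).
\end{equation}

It remains to estimate the expectation of $\int_\T P^2$. Let $\Theta(k)=|\sum_{j<L}e(jk\alpha)|^2$. By Parseval's identity,
\begin{equation}\label{parseval}
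\E_n\int_\T P^2=2\sum_{k\ge1}\Theta(k)\,|\hat K_h(k)|^2\,|\hat\rho(k)|^2\,\E_n|\hat\nu_w(k)|^2 .
\end{equation}
Stationary phase gives, for $k\ge1$,
\[
\hat K_h(k)=\int_0^1h(y)e(kG(y))\dd y=\frac1{\sqrt{\gamma k}}\sum_\pm h(y_\pm)\,e\big(kG(y_\pm)\pm\tfrac18\big)+O(1/k).
\]
By (\ref{beta}), the two phase factors differ by a factor $i$. Hence
\begin{equation}\label{phase}
|\hat K_h(k)|^2=\frac{h(y_+)^2+h(y_-)^2}{\gamma k}+O(k^{-3/2}).
\end{equation}

Let $\Theta_m=\sum_{2^m\le k<2^{m+1}}\Theta(k)/k$. We claim that
\begin{equation}\label{blocks}
\Theta_m\le C2^m,\qquad\Theta_m=L\ln2+O(L^22^{-m}).
\end{equation}
The first bound holds because $\Theta(k)\le|k\alpha|_\T^{-2}$ and the points $k\alpha$, $0\le k<2^{m+1}$, are $c2^{-m}$-separated. For the second we use the Montgomery--Vaughan inequality \cite{mv} in the following form. If the points $v_j\in\T$ are $\delta$-separated and $k$ runs over $R$ consecutive integers, then
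\[
\sum_k\Big|\sum_jc_je(kv_j)\Big|^2=\big(R+O(1/\delta)\big)\sum_j|c_j|^2 .
\]
Thus the sum of $\Theta$ over $R$ consecutive integers is $LR+O(L^2)$, and partial summation gives the claim.

Group the terms of (\ref{parseval}) into these dyadic blocks, and use $|\hat\rho(k)|\le\min(1,NJ/k)$. The blocks with $2^m\le L$ contribute $O(L)$ in total, and so do those with $2^m\ge NJ$. There are at most $2l$ other blocks, and each contributes $O(L)$. With (\ref{local}), this proves $\E_nZ^2\le CLl$.

If $L\ge\tau N$, all blocks except those with $n\le m<n+l$ contribute $O_\tau(N)$ in total, and so does the error term of (\ref{phase}). Let $k$ belong to one of the remaining blocks. Then $|\hat\rho(k)|^2=1+O(2^{m-n-l})$. The measure $\nu_w$ gives mass $1/2$ to the $4\delta_{l+2}$-neighbourhood of each of $t_{w0}$ and $t_{w1}$, so
\[
\E_n|\hat\nu_w(k)|^2=\tfrac12+\tfrac12\E_n\cos2\pi k(t_{w1}-t_{w0})+O(2^{m-n_{l+2}}).
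\]
The expectation of the cosine is $1+O(k\delta_{l+1})$, and it is also $O(1/(k\delta_{l+1}))$. Therefore
\[
\E_n|\hat\nu_w(k)|^2=J2^{-\lambda(m)}+O\big(2^{-|m-n_{l+1}|}+2^{m-n_{l+2}}\big).
\]
All these errors have bounded sums over $n\le m<n+l$, as do the relative errors $L2^{-m}$ in (\ref{blocks}). Inserting the main terms in (\ref{parseval}) gives (\ref{second}). $\square$

\medskip
For $\psi\in L^1(\T)$, let $Y_n\psi(u)\in C[0,1]$ be the polygonal path that takes the value $S_{iN/J}\psi(u)/a(N)$ at the grid point $i/J$, for $0\le i\le J$. It is linear in $\psi$, and
\begin{equation}\label{path}
\int_\T\|Y_n\psi(u)\|_\infty\dd u\le[\psi]_N/a(N).
\end{equation}
We define $\sigma(A)$ by (\ref{sigma}) for all smooth real $A$, whatever their mean.

\begin{Lemma}\label{annealed}
Let $A$ be smooth and real. The law of $Y_n\psi_{A,n}(u)$ under $\PP_n$ converges to that of $\sigma(A)W$, uniformly in $u$ and in the frozen digits. Moreover $\E_n\|Y_n\psi_{A,n}(u)\|_\infty\le C\|A\|_{C^2}$.
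\end{Lemma}
\emph{Proof.} Assume $\|A\|_{C^2}\le1$. Let $u$ and the frozen digits depend on $n$ in any way, and write $Y$ for the path. It is a sum of $J$ independent paths. For grid points $s<t$, let $X_w$ be the increment on $[s,t]$ of the path indexed by $w$. Lemma \ref{moments}, with $L=(t-s)N$, and (\ref{Lambda}) give
\begin{equation}\label{array}
|X_w|\le C/\sqrt l,\qquad\sum_w|\E_nX_w|\le C/J,\qquad\sum_w\E_nX_w^2\le C(t-s).
\end{equation}
For fixed dyadic rationals $s<t$, (\ref{second}) gives
\[
\sum_w\E_nX_w^2=(t-s)\frac{\ln2}\gamma\sum_w\frac{A(x_w,y_+)^2+A(x_w,y_-)^2}{2J}+O(1/l).
\]
Since $Q\cap I_w$ has measure $1/(2J)$, this tends to $(t-s)\sigma^2(A)$. The variances of the increments determine the covariances. By Lindeberg's theorem, the finite dimensional distributions of $Y$ at dyadic times converge to those of $\sigma(A)W$.

For tightness and for the last assertion we may assume $A\ge0$, since $A=(A+1)-1$. Then $X_w\ge-C\sqrt{t-s}$, by the last part of Lemma \ref{maximal}. Bernstein's inequality for the lower tail only needs this one-sided bound and the second moments in (\ref{array}). Since $1/J\le t-s$, it gives
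\[
\PP_n\big(Y(t)-Y(s)\le-x\sqrt{t-s}\big)\le Ce^{-cx}\qquad(x>0).
\]
For $i\le l$, let $D_i$ be the largest negative part of an increment of $Y$ on a dyadic interval of length $2^{-i}$. Then $\E_nD_i^4\le C2^i4^{-i}$. So $D_i^*=\sum_{j=i}^lD_j$ satisfies $\E_nD_i^*\le C2^{-i/4}$.

Let $[s,t]$ be a dyadic interval of length $2^{-i}$, and let $r$ be a grid point in it. Both $[s,r]$ and $[r,t]$ are unions of dyadic intervals of distinct lengths. Hence
\[
Y(s)-D_i^*\le Y(r)\le Y(t)+D_i^*,
\]
and this extends to all $r\in[s,t]$ by interpolation. The case $i=0$ bounds $\E_n\|Y\|_\infty$. In general, the oscillation of $Y$ on $[s,t]$ is at most $|Y(t)-Y(s)|+2D_i^*$. For fixed $i$ these increments converge jointly to Brownian increments. Letting $n\to\infty$ and then $i\to\infty$ proves tightness. $\square$

\medskip
We can now remove the randomness of $\xi$.

\begin{Lemma}\label{quenched}
There exists $\xi\in\Omega$ such that, for every smooth real $A$, the law of $Y_n\varphi_A(u)$, with $u$ uniform on $\T$, converges to that of $\sigma(A)W$.
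\end{Lemma}
\emph{Proof.} Take a countable $C^5$-dense set of smooth real functions. Take also a countable family of functions on $C[0,1]$, bounded by $1$ and $1$-Lipschitz, that determines weak convergence. Enumerate all pairs as $(A_i,\Psi_i)$, $i\ge1$. With $e_p(x,y)=e(p_1x+p_2y)$, set
\[
U_{n,i}=\int_\T\Psi_i\big(Y_n\psi_{A_i,n}(u)\big)\dd u,\qquad
V_n=\sum_{p\in\Z^2}(1+|p|)^{-5}\int_\T\|Y_n\psi_{e_p,n}(u)\|_\infty\dd u .
\]
By Lemma \ref{annealed}, $\E_nU_{n,i}$ converges uniformly to $U_i=\E\Psi_i(\sigma(A_i)W)$. Since $\|e_p\|_{C^2}\le C(1+|p|)^2$, the same lemma gives $\E_nV_n\le C_0$ for a constant $C_0$. We apply Proposition \ref{select} with $d_n=6l+6$ and
\[
\Delta_n=\sum_{i\ge1}2^{-i}|U_{n,i}-U_i|+\max(V_n-C_0,0).
\]
The conditions on $d_n$ follow from $n_{l+1}\ge4n_l$.

Let us check 1). If $\xi$ and $\xi'$ lie in the same atom of $\mathcal F_{n+d_n}$, each $t_w$ differs by at most $\min(2^{-n-2l},\delta_{|w|})$. By (\ref{scales}), the two functions $F$ differ on $Q$ by at most $Cl/(NJ^2)$. By Lemma \ref{cut} and (\ref{easy}), the two functions $\psi_{A,n}$ differ in the seminorm $[\,\cdot\,]_N$ by at most
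\[
C\|A\|_{C^2}\sqrt{lN}/J\le C\|A\|_{C^2}\,a(N)/\sqrt J .
\]
Together with (\ref{path}), this gives 1).

Let us check 2). Changing the free digits of one group changes only one term of $\psi_{A,n}$. By Lemma \ref{maximal}, the change has seminorm at most
\[
C\|A\|_{C^2}\sqrt N/J\le C\|A\|_{C^2}\,a(N)/\sqrt{Jl}.
\]
So (\ref{mcd}) applies under $\PP_n$ to $V_n$ and to each $U_{n,i}$, with $J\epsilon^2=O(1/l)$. For fixed $\eta>0$, only finitely many indices $i$ matter. Thus $\PP_n(\Delta_n>\eta)\le C_\eta e^{-c_\eta l}\le d_n^{-2}$ for large $n$. As $n-d_n\le m_n$, this implies 2).

Choose $\xi$ with $\Delta_n(\xi)\to0$. Then $Y_n\psi_{A,n}$ converges in law to $\sigma(A)W$ for $A$ in the dense set, and $V_n$ is bounded. Expanding any smooth $A$ in a Fourier series, we get
\[
\int_\T\|Y_n\psi_{A,n}(u)\|_\infty\dd u\le C\|A\|_{C^5}V_n .
\]
So the convergence extends to all smooth real $A$. By Lemma \ref{approx} and (\ref{path}), we may replace $\psi_{A,n}$ by $\varphi_A$. $\square$

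\medskip
Fix this $\xi$, and hence $f$. Extend $S_j\psi$ to real $j$ by linear interpolation. We say that $\psi$ is \emph{diffusive with coefficient} $\sigma$ if, for $u$ uniform and for every $R>0$, the path $t\mapsto S_{tT}\psi(u)/a(T)$ converges in law in $C[0,R]$ to $\sigma W$ as $T\to\infty$.

We claim that $\varphi_A$ is diffusive with coefficient $\sigma(A)$ for every smooth real $A$. If $A\ge0$, then $S_j\varphi_A\ge-C\sqrt j$ by (\ref{phiA}) and Lemma \ref{maximal}. So if $j$ lies between consecutive multiples $j'<j''$ of $N/J$,
\[
S_{j'}\varphi_A-C\sqrt{N/J}\le S_j\varphi_A\le S_{j''}\varphi_A+C\sqrt{N/J}.
\]
By Lemma \ref{quenched}, the largest increment of $Y_n\varphi_A$ between consecutive grid points tends to $0$ in probability. So does, therefore, the uniform distance between $Y_n\varphi_A$ and $t\mapsto S_{tN}\varphi_A/a(N)$. By linearity this holds for all $A$. We get the required convergence in $C[0,1]$ along $T=2^n$. For general $T$ and $R$, choose $n$ with $2^{n-1}<RT\le2^n$. By (\ref{Lambda}), $a(2^n)/a(T)\sim\sqrt{2^n/T}$, and the claim follows from the scaling invariance of $W$.

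The passage to the flow is standard (compare \cite{mt}); the change of measure in it is Eagleson's argument \cite{eag}.

\begin{Lemma}\label{suspension}
Consider a special flow over the rotation by $\alpha$, with roof $\varphi$ of integral $\bar\varphi$. Let $A$ be bounded and of mean zero, with passage integral $\varphi_A$. Suppose that $\varphi$ is diffusive, and that $\varphi_A$ is diffusive with coefficient $\sigma$. Then, under the invariant probability measure, $t\mapsto a(T)^{-1}\int_0^{tT}A\circ\Phi_s\dd s$ converges in law in $C[0,1]$ to $\sigma\bar\varphi^{-1/2}W$.
\end{Lemma}
\emph{Proof.} Take $R>1/\bar\varphi$. As the paths associated with $\varphi$ are tight,
\begin{equation}\label{jumps}
\max_{j\le RT+1}\varphi(u+j\alpha)=o(a(T))\quad\text{in probability}.
\end{equation}
Let $Z_T(u)\in C[0,R]$ be the path associated with $\varphi_A$. Since $|\varphi_A|\le\|A\|_\infty\varphi$, (\ref{jumps}) shows that $\|Z_T(u+\alpha)-Z_T(u)\|_\infty\to0$ in probability. If $\Psi$ is bounded and Lipschitz, any weak-$*$ limit of $\Psi(Z_T)$ in $L^\infty(\T)$ is thus invariant under the rotation, hence constant. It follows that $Z_T$ still converges in law to $\sigma W$ when $u$ has density $\varphi/\bar\varphi$.

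Let $r(t)$ be the number of returns up to time $t$. By the ergodic theorem, $r(tT)/T\to t/\bar\varphi$ almost surely, uniformly for $t\in[0,1]$. By (\ref{jumps}), the incomplete passages are negligible. So the path in the statement is uniformly close in probability to $t\mapsto Z_T(u)(r(tT)/T)$. This converges in law to $t\mapsto\sigma W(t/\bar\varphi)$. $\square$

\medskip
For the flow (\ref{flow}) we have $\bar\varphi=1$, and Proposition \ref{main} is proved. $\square$

\medskip
\noindent\emph{Proof of Corollary \ref{surfaces}.} By Lemma \ref{ergodic}, a flow that satisfies the CLT has an orbit that is dense in both time directions. On the sphere and the projective plane this is excluded by the Poincar\'e--Bendixson theorem. On the Klein bottle every recurrent orbit is fixed or periodic \cite{mar}.

Every other closed connected surface is obtained from the torus by adding handles or cross-caps. We add them along orbit segments, in the manner of Blokhin \cite{blo}. Take a flow box of (\ref{flow}) with compact closure in the strip $0<y<1$ and away from the fixed points. It has coordinates $(s,u)$ in which the vector field is $\partial_s$ and the area is $\mathrm ds\dd u$. Slit it along a compact segment of $\{u=u_1\}$. Divide the two lips into arcs, labelled in the direction of the flow as follows:
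\[
\text{handle: upper lip }\mathsf{abc},\ \text{lower lip }\mathsf{cba};\qquad
\text{cross-cap: upper lip }\mathsf{aab},\ \text{lower lip }\mathsf{b}.
\]
Multiply the vector field by a positive function, smooth on the slit surface, so that arcs with the same label are traversed in the same time. We take this function equal to $1$ near the two tips and outside a compact part of the box, and depending only on $s$ near each lip. Near the lips we then have coordinates $(\tau,u)$ in which the field is $\partial_\tau$ and the invariant density is $\mathrm d\tau\dd u$. Glue the arcs with the same label by maps of the form $(\tau,u-u_1)\mapsto(\tau+\mathrm{const},\pm(u-u_1))$. These maps preserve the field and the density.

In the first case the seam has three edges and two vertices, both of total angle $4\pi$. The Euler characteristic drops by $2$, and orientability is preserved. In the second case the seam has two edges and two vertices, of angles $4\pi$ and $2\pi$. The Euler characteristic drops by $1$, and the surface is not orientable.

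At a vertex of angle $4\pi$, take as a chart a complex coordinate $z$ such that $z^2$ is a flat coordinate with real part $\tau$, measured from the vertex. Multiply the field by a further function that equals $4|z|^2$ near $z=0$, is positive elsewhere, and equals $1$ outside a small disc. Divide the density by the same function. Near $z=0$ the field becomes $\dot z=2\bar z$, and the density becomes the Lebesgue measure in $z$. Repeating the operation in disjoint boxes, we obtain a smooth flow with a smooth positive invariant density on the required surface $M$.

The orbits that avoid the slits have only been reparametrized. So the new flow is again a special flow over the rotation by $\alpha$. Write a smooth function on $M$ as $A=A_1+A_2$, where $A_2$ is supported in the modified boxes and $A_1$ vanishes near every point where a change was made. Then $A_1$ is a smooth function on $\T^2$ with the same passage integral as before. So $\varphi_{A_1}$ is diffusive with coefficient $\sigma(A_1)$.

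The only fixed points in the support of $A_2$ are linear saddles. Integrating along the hyperbolas near them shows that $\varphi_{A_2}$ is $C^1$ off a finite set. At distance $r$ from this set, it is $O(1+|\ln r|)$ and its derivative is $O(1/r)$. Cutting at $r=1/L$ and using (\ref{easy}), we get $[\varphi_{A_2}]_L=O(\ln^2L)=o(a(L))$.

Hence $\varphi_A$ is diffusive with coefficient $\sigma(A_1)$. This applies in particular to the roof, for which $A=1$. Lemma \ref{suspension} now gives the CLT, and the invariance principle, on $M$. The variance is positive for any $A$ of mean zero that equals $1$ on $Q\times\{y_+,y_-\}$. $\square$

\end{document}
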